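\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}

\title{Size-Ramsey numbers of planar graphs of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-color size-Ramsey number of a graph $H$ is the least number of edges in a graph all of whose $k$-edge-colorings contain a monochromatic copy of $H$. Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner bounded it by $\tilde O(n^{3/2-1/(2\Delta)})$ for $n$-vertex planar graphs of constant maximum degree $\Delta$. We prove the bound $\Delta^{C}n$ for all planar graphs, where $C$ depends only on $k$ and $\Delta$ may be any function of $n$. This is best possible up to the value of $C$. Our proof combines circle packings with a regularity lemma for Ramanujan cubical complexes whose constants do not depend on the degree of the complex.
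\end{abstract}

\section{Introduction}

A \emph{host} graph $G$ is $k$-Ramsey for a graph $H$ if every coloring of $E(G)$ with $k$ colors contains a monochromatic copy of $H$. The size-Ramsey number $\hat r_k(H)$, introduced by Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS}, is the minimum number of edges of such a host.

Trees are well understood. Beck~\cite{Beck1} proved that paths have linear size-Ramsey numbers, and Friedman and Pippenger~\cite{FP} extended this to bounded-degree trees. For $n$-vertex trees of arbitrary maximum degree $\Delta$, Haxell and Kohayakawa~\cite{HK} proved the bound $O(\Delta n)$. This order is attained by trees with two vertex classes of linear size~\cite{Beck2}. Linear bounds also hold when both the degree and the treewidth are constant~\cite{Berger,KLWY}.

Bounded degree alone does not suffice. R\"odl and Szemer\'edi~\cite{RS} found graphs of maximum degree three with superlinear size-Ramsey number, and Tikhomirov~\cite{Tik} raised their lower bound to $ne^{c\sqrt{\log n}}$. One therefore asks which structural assumptions make a graph behave like a tree, and planarity is the first test case. Responding to a question of Kam\v cev, Liebenau, Wood and Yepremyan~\cite{KLWY}, Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner~\cite{DKMPS} proved $\hat r_k(H)=\tilde O(n^{3/2-1/(2\Delta)})$ for graphs of constant maximum degree $\Delta$ in any proper minor-closed class. For the square grid, Conlon, Nenadov and Truji\'c~\cite{CNT} obtained $O(n^{5/4})$.

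We show that the bound for trees extends to all planar graphs, up to a polynomial in the degree.

\begin{thm}\label{thm:planar}
For every $k$ there is $C$ such that every $n$-vertex planar graph $H$ of maximum degree $\Delta\ge2$ satisfies
\[\hat r_k(H)\le \Delta^{C}n.\]
\end{thm}

No relation between $\Delta$ and $n$ is assumed. The bound is linear for constant degree, it is $n(\log n)^{O(1)}$ for polylogarithmic degree, and it is $n^{1+o(1)}$ whenever $\Delta=n^{o(1)}$.

Theorem~\ref{thm:planar} follows from a geometric statement. Call a connected graph of maximum degree at most $\Delta$ a \emph{$(d,\Delta)$-ball graph} if its vertices $v$ can be represented by Euclidean balls in $\R^d$ with disjoint interiors, centers $x_v$ and radii $r_v$, so that for every edge $uv$ the two balls touch and $r_u\le 2^\Delta r_v$.

\begin{thm}\label{thm:ball}
For all $k,d$ there is $C$ with the following property. For all $\Delta\ge 2$ and $n$ there is a graph with at most $\Delta^Cn$ vertices and maximum degree at most $\Delta^C$ in which every $k$-coloring of the edges has a color class containing all $(d,\Delta)$-ball graphs on at most $n$ vertices.
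\end{thm}

Thus one color class is universal. The degree bound shows that the degree Ramsey number~\cite{KMW} of a planar graph is polynomial in its maximum degree. Grids of any fixed dimension are ball graphs, so their size-Ramsey numbers are linear (see~\cite[Question 6.2]{LPY}). Our proof uses compactness and gives no explicit value of $C$. We do not know whether $O_k(\Delta n)$ is the truth for planar graphs, and we do not treat other minor-closed classes.

The host is built on a finite quotient of a product of trees, and is covered by overlapping cliques. We show that in one color almost all of these cliques look like the same graphon. The obstacle is that this graphon may have a continuous group of symmetries. In that case the regular sets of neighboring cliques can be matched only approximately, and the errors could add up around long cycles of $H$. We embed $H$ from large balls to small ones and average the errors at every scale, which keeps them bounded. Large degrees cause a second difficulty: the neighbors of one vertex must be spread over many cliques, and its image need not have red neighbors in all of them. We therefore choose the image first and the cliques afterwards. The geometry ensures that each choice is subject to a number of conditions independent of $\Delta$.

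Several ingredients have earlier sources. The greedy choice of images follows Chen and Schelp's proof that planar graphs have linear Ramsey numbers~\cite{CS}, and the grouping of scales is modeled on tree-partitions~\cite{DO}. Symmetry groups of graphons were studied by Lov\'asz and Szegedy~\cite{LS}. Our removal of bad cells resembles the fat faces of Evra and Kaufman~\cite{EK}, and the bootstrap closure which controls congestion is close to the one used by Gir\~ao and Hurley~\cite{GH}.

\medskip\noindent\textbf{Organization.} In Section~\ref{sec:structure} we reduce Theorem~\ref{thm:planar} to Theorem~\ref{thm:ball} and decompose ball graphs into scales. In Section~\ref{sec:proof} we construct the host, state the regularity lemma and prove Theorem~\ref{thm:ball}. The regularity lemma is proved in the appendix.

\medskip\noindent\textbf{Notation.} On $\R^d$ we use the maximum norm $|\cdot|$, and $Q(x,\rho)$ is the box $\{z:|z-x|\le\rho\}$. Matrices carry the Frobenius norm $\|\cdot\|$. A set \emph{cuts} $Q$ if it contains some but not all points of $Q$. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$.

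\section{Structural results}\label{sec:structure}

We first show that Theorem~\ref{thm:ball} implies Theorem~\ref{thm:planar}.

\begin{lem}
Every $n$-vertex planar graph of maximum degree $\Delta\ge2$ is a subgraph of an $n$-vertex $(2,O(\Delta))$-ball graph.
\end{lem}
\begin{proof}
Join the components in a chain. By a theorem of Kant and Bodlaender~\cite{KB}, further edges can be added to obtain a triangulation of maximum degree $O(\Delta)$. Surround it by three new vertices, forming a triangulation in which all old vertices are interior. By the circle packing theorem this is the contact graph of discs with disjoint interiors, and each old disc is surrounded by its neighbors. The sharp ring lemma says that each of $\ell$ discs surrounding a unit disc has radius at least $1/(F_{2\ell-3}-1)\ge 4^{-\ell}$, where $F_j$ is the $j$th Fibonacci number (see~\cite{Ste,Vas}). Now delete the three new discs.
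\end{proof}

The next lemma groups the balls into generations, using a scale which varies from place to place. Every edge joins equal or consecutive generations, and the degree enters only in (S5).

\begin{lem}\label{lem:tiles}
For every $d$ there is $M$ such that the following holds for every $n$-vertex $(d,\Delta)$-ball graph $H$. There are functions $\rho_t:\R^d\to(0,\infty)$ and partitions $\cT_t$ of $\R^d$ into Borel sets called \emph{tiles}, for $t\ge0$, with $\cT_0=\{\R^d\}$ and the properties below. Here
\[V_t=\{v:r_v\ge\rho_t(x_v)\},\qquad W_t=V_t\setminus V_{t-1},\qquad Q_t(x)=Q(x,20\rho_t(x)),\]
and $V(H)$ is ordered by listing $W_1,W_2,\dots$ in turn, each by non-increasing radius. A tile of $\cT_t$ is \emph{active} if it contains $x_v$ for some $v\notin V_t$.
\begin{enumerate}[label=\textup{(S\arabic*)},itemsep=1pt]
\item Each $\rho_t$ is $\frac1{100}$-Lipschitz and $\rho_{t+1}\le\rho_t/(1000d)$. Moreover $V_0=\varnothing$, and all neighbors of $V_t$ lie in $V_{t+1}$.
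\item For $t\ge1$, the tile of $\cT_t$ containing $x$ lies in $Q(x,2\rho_t(x))$, and at most $M$ tiles from $\cT_1,\dots,\cT_t$ altogether cut $Q_t(x)$.
\item At most $M$ vertices of $V_t$ have a neighbor $w\notin V_t$ with $x_w\in Q_t(x)$.
\item For every vertex $u$, at most $M$ vertices which come no later than $u$ are adjacent to a later neighbor of $u$.
\item Every tile of $\cT_t$ meets at most $M\Delta^2$ active tiles of $\cT_{t+1}$ and contains at most $M\Delta^2$ centers of vertices of $W_{t+1}$. There are at most $M\Delta n$ active tiles in total.
\end{enumerate}
\end{lem}
\begin{proof}
Implicit constants depend only on $d$. By comparing volumes we see that
\begin{equation}\label{eq:pack}
\text{a box of radius $O(\rho)$ meets $O(1)$ balls of radius at least $\rho$.}
\end{equation}
Put $b=1000d$ and $\rho_0\equiv4n\max_v r_v$. Let $N_t$ be the set of vertices outside $V_t$ with a neighbor in $V_t$, and define
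\[\rho_{t+1}(x)=\min\Big\{\frac{\rho_t(x)}{b},\ \min_{w\in N_t}\Big(r_w+\frac{|x-x_w|}{100}\Big)\Big\}.\]
This gives (S1).

A \emph{brick} of side $s=2^j$, $j\in\mathbb Z$, is a set $s(z+[-\frac12,\frac12)^d)$ with $z\in\mathbb Z^d$. Its \emph{walls} are the hyperplanes containing its facets. They sit at odd multiples of $s/2$, so a wall determines the side $s$. For $t\ge1$, let $\cB_t$ consist of the bricks whose side satisfies $\rho_t(x)/2<s\le\rho_t(x)$ at some point $x$ of the brick. These bricks cover $\R^d$, and $s/2\le\rho_t\le3s$ throughout each of them. Enumerate $\cB_t$ and remove from each brick all earlier ones. The non-empty sets so obtained form $\cT_t$.

The first part of (S2) is immediate. Let $1\le j\le t$. As $Q_t(x)\subseteq Q_j(x)$, the bricks of $\cB_j$ meeting $Q_t(x)$ have sides in $[\rho_j(x)/4,4\rho_j(x)]$, so there are $O(1)$ of them. If a tile of $\cT_j$ cuts $Q_t(x)$, then so does one of these bricks, and one of its walls meets $Q_t(x)$. The ranges of sides are disjoint for different $j$, so different $j$ give different walls. Parallel walls among these are at least $\rho_t(x)/8$ apart. Hence only $O(1)$ values of $j$ occur, which proves (S2).

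For (S3), write $\rho=\rho_t(x)$ and let $u\in V_t$ have such a neighbor $w$. Then $r_w<\rho_t(x_w)\le2\rho$, so the ball of $u$ meets $Q(x,22\rho)$. Also $r_u\ge\rho_t(x_u)\ge\rho-(22\rho+r_u)/100$, whence $r_u\ge\rho/2$. Now apply~\eqref{eq:pack}. We note for later that $r_w\ge2^{-\Delta-1}\rho$.

For (S4), let $u\in W_t$ and let $w$ be a later neighbor. Either $w\in W_t$ and $r_w\le r_u$, or $r_w<\rho_t(x_w)\le r_u+(r_u+r_w)/100$. In both cases $r_w\le2r_u$, so the ball of every neighbor $u'$ of $w$ meets $Q(x_u,5r_u)$. Suppose that $u'$ comes no later than $u$. Either $u'\in W_t$ and $r_{u'}\ge r_u$, or $r_{u'}\ge\rho_{t-1}(x_{u'})\ge r_u-(5r_u+r_{u'})/100$. So $r_{u'}\ge r_u/2$, and~\eqref{eq:pack} applies again.

For (S5), let $x\in B\in\cT_t$ with $t\ge1$, and write $\rho=\rho_t(x)$. At a point $z\in B$, the value $\rho_{t+1}(z)$ is either $\rho_t(z)/b$, or $r_w+|z-x_w|/100$ for some $w\in N_t$ with $x_w\in Q_t(x)$. By (S3) there are $O(\Delta)$ such $w$. Thus a brick of $\cB_{t+1}$ meeting $B$ either has side $\Theta(\rho)$, or has side $s\in[2^{-\Delta-3}\rho,\rho]$ and is within distance $300s$ of one of these $x_w$. There are $O(\Delta^2)$ such bricks, and by~\eqref{eq:pack} each contains $O(1)$ centers from $V_{t+1}$. For $t=0$, all centers lie in $O(1)$ bricks of $\cB_1$, because $H$ is connected.

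It remains to count the active tiles. Call $v$ \emph{$s$-small} if $r_v\le3s$. A brick belongs to at most one $\cB_t$, so it suffices to count bricks of side $s\le\rho_0$ containing the center of an $s$-small vertex. Take a walk of length at most $2n$ which starts at a largest ball and visits every vertex. A maximal run of $s$-small vertices whose centers trace a curve of length $\ell$ meets $O(1+\ell/s)$ bricks of side $s$. An edge $uv$ of the walk lies in a run only if $s\ge\max(r_u,r_v)/3$, so it contributes $O(1)$ to the sum of the terms $\ell/s$ over all $s$. It enters a new run for at most $\Delta+1$ values of $s$. Finally, the first vertex is $s$-small for $O(\log 2n)$ values $s\le\rho_0$. The total is $O(\Delta n)$.
\end{proof}

\section{Proof of main result}\label{sec:proof}

\subsection{The host graph}

Let $X=T_1\times\dots\times T_D$ be a product of infinite regular trees. A \emph{cube} is a product of one vertex or one edge from each tree. Its \emph{directions} are the coordinates in which it is an edge. In each other coordinate it has a \emph{parity}, given by the bipartition of that tree. If $i$ is not a direction of a cube $c$, an \emph{$i$-step} at $c$ is an edge of $T_i$ at the $i$th coordinate of $c$. Replacing this coordinate by the edge gives an \emph{extension} of $c$, and replacing it by the other endpoint gives a \emph{translate}.

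\begin{thm}[Jordan and Livn\'e, cf.\ Theorem 3.1 in~\cite{JL}]\label{thm:JL}
For every $D$ there is $K$ such that for all $p\ge16$ and $n\ge1$ there are regular trees $T_i$ of degrees $p_i\in[p,Kp]$ and a group $\Gamma\le\prod_{i=1}^D\operatorname{Aut}(T_i)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item $\Gamma$ preserves parities and acts freely on the vertices of $X$, with between $pn$ and $Kp^3n$ orbits.
\item Fix a set of directions $J$, a coordinate $i\notin J$, and parities outside $J\cup\{i\}$. The orbits of the corresponding cubes, joined by translation along $i$-steps, form a connected bipartite $p_i$-regular multigraph. Its normalized eigenvalues other than $\pm1$ have modulus at most $2/\sqrt p$.
\end{enumerate}
\end{thm}

Concretely, take the numbers $p_i-1$ to be distinct odd primes, and take a larger prime $\ell=\Theta_D(pn^{1/3})$. Then $\Gamma$ is the principal congruence subgroup of level $\ell$ in the group of norm-one Hurwitz quaternions with the primes $p_i-1$ inverted, and it has $\Theta_D(\ell^3)$ vertex orbits. The case of the Ramanujan--Petersson conjecture needed in~\cite{JL} is the classical one of weight two over $\mathbb Q$.

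The host $G=G(D,p,n,s)$ has vertex set $(\Gamma\backslash V(X))\times[s]$. Two distinct vertices are adjacent if their first coordinates have representatives in a common cube. So $G$ has at most $Kp^3sn$ vertices and maximum degree at most $s(Kp+1)^D$. The \emph{pool} of a cube $c$ is $\Pi(c)=V(c)\times[s]$. It maps naturally to a clique of $G$. Given a coloring of $G$, we call two elements of pools red-adjacent if their images are joined by a red edge.

We shall move only in a set $I\subseteq[D]$ of $m$ directions. Given $I$, a \emph{cell} is a cube whose directions include $[D]\setminus I$, and a \emph{site} is a cell with no further direction. The \emph{faces} of a cell are the cells contained in it. There are at most $3^m$ of them, including at most $2^m$ sites. Sites lying in a common cell \emph{span} the smallest such cell.

For $J\subseteq I$, let $\cC_J$ be the set of orbits of cells whose directions in $I$ are exactly $J$. For $c\in\cC_J$ and $S\subseteq\cC_J$, let $A(c,S)$ be the sum over $i\in I\setminus J$ of the proportion of $i$-steps which translate $c$ into $S$. Call $S$ \emph{$\theta$-closed} if $A(c,S)<\theta$ for all $c\notin S$. Intersections of $\theta$-closed sets are $\theta$-closed, so every set $Z$ has a smallest $\theta$-closed superset $\overline Z$.

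\begin{lem}\label{lem:closure}
Suppose that $p\ge(8m/\theta)^2$ and that $Z\subseteq\cC_J$ has density less than $\theta/(m2^{m+3})$. Then $|\overline Z|\le2|Z|$, and every non-empty $S\subseteq\overline Z$ contains an element $c$ with $A(c,S)<\theta$.
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:JL}(ii) to each choice of parities. If $0<|S|\le2|Z|$, it gives
\[\sum_{c\in S}A(c,S)\le m\Big(\frac2{\sqrt p}+2^m\frac{|S|}{|\cC_J|}\Big)|S|<\frac\theta2|S|.\]
We obtain $\overline Z$ by starting from $S=Z$ and repeatedly adding an element $c$ with $A(c,S)\ge\theta$. After $|Z|$ additions the inequality would fail. Both assertions follow.
\end{proof}

\subsection{Regularity method}

A pair $(U,U')$ of subsets of pools is \emph{$(\eps,\beta)$-dense} if for all $Z\subseteq U$ and $Z'\subseteq U'$ with $|Z|\ge\eps|U|$ and $|Z'|\ge\eps|U'|$, at least $\beta|Z||Z'|$ pairs in $Z\times Z'$ are red-adjacent. The following lemma provides sets forming dense pairs at almost every site. They are indexed by a compact group, and the elements $g(y,y')$ say how to match the sets at different sites.

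\begin{lem}\label{lem:reg}
For all $k$, $m$ and $\chi\ge2$ there is $\beta\in(0,1)$ such that the following holds for every $\eps>0$ and all $D\ge D_0(k,m,\chi,\eps)$. Let $p\ge16$, $n\ge1$ and $s\ge D$, and color the edges of $G(D,p,n,s)$ with $k$ colors. Then there exist
\begin{itemize}[itemsep=0pt]
\item a color, say red, an $m$-set $I\subseteq[D]$, and a $\Gamma$-invariant family of \emph{regular} cells, closed under taking faces;
\item a compact group $\cG$ of orthogonal matrices and a number $\kappa>0$;
\item elements $g(y,y')\in\cG$ for all sites $y,y'$ in a common regular cell, with $g(y,y)=1$;
\item sets $U_a(y,h)\subseteq\Pi(y)$ for all regular sites $y$, $h\in\cG$ and $a\in[\chi]$, each of size at least $|\Pi(y)|/\sqrt D$,
\end{itemize}
with the following properties.
\begin{enumerate}[label=\textup{(R\arabic*)},itemsep=1pt]
\item In each $\cC_J$, all but an $\eps$-fraction of the orbits are regular.
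\item If $y,y',y''$ lie in a common regular cell, then $\|g(y,y')g(y',y'')-g(y,y'')\|\le\kappa$.
\item The nearest-point projection $\pi$ onto $\cG$ is well defined and $2$-Lipschitz on the matrices within distance $10\kappa$ of $\cG$.
\item If $a\ne a'$ and $\|hg(y,y')-h'\|\le100\kappa$, then $(U_a(y,h),U_{a'}(y',h'))$ is $(\eps,\beta)$-dense.
\end{enumerate}
\end{lem}

We defer the proof to the appendix. Next we pass to a family of regular cells which can always be extended.

\begin{lem}\label{lem:clean}
In Lemma~\ref{lem:reg}, suppose that $\eps,1/p\ll\delta,1/m$. Then there is a non-empty family of regular cells, called \emph{clean}, which is closed under taking faces and has the following property. If $c$ is clean and $i\in I$ is not a direction of $c$, then all but a $\delta$-fraction of the $i$-steps give a clean extension of $c$.
\end{lem}
\begin{proof}
Put $\theta=\delta/(2\cdot3^m)$. We define $Z_J\subseteq\cC_J$ by downward induction on $|J|$. Take the irregular cells, together with the cells for which, for some $i\in I\setminus J$, at least a $\theta$-fraction of the $i$-steps give an extension in $Z_{J\cup\{i\}}$. Let $Z_J$ be the $\theta$-closure of this set. By Markov's inequality and Lemma~\ref{lem:closure}, every $Z_J$ has density $O_{m,\delta}(\eps)$.

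Call a cell clean if none of its faces belongs to any $Z_J$. Most sites are clean. A face of an extension of a clean cell $c$ is a face $c'$ of $c$, an extension of such a $c'$, or a translate of such a $c'$. For each $c'$, each of the last two lies in some $Z_J$ for less than a $\theta$-fraction of the steps. Summing over $c'$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ball}}

\noindent\textbf{Constants.} Take $M$ from Lemma~\ref{lem:tiles}, put $\chi=M+1$ and $m=M^2+M+1$, and take $\beta$ from Lemma~\ref{lem:reg}. Choose
\[1/D\ll\eps\ll\delta\ll\beta,1/M,\]
and take $K$ from Theorem~\ref{thm:JL}. All of these depend only on $k$ and $d$. Set
\[p=D\Delta^4,\qquad s=\lceil DM\Delta^2(Kp)^{D+1}\rceil .\]
Then $G=G(D,p,n,s)$ has the required order and maximum degree. Given a $k$-coloring of $G$, apply Lemmas~\ref{lem:reg} and~\ref{lem:clean}. Let $H$ be any $(d,\Delta)$-ball graph on at most $n$ vertices, and apply Lemma~\ref{lem:tiles}. We shall find a red embedding $\phi$ of $H$.

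Every vertex has at most $M$ earlier neighbors, by (S4) applied to the last of them. So there is a proper coloring $a:V(H)\to[\chi]$. Also, (S1) and $|x_u-x_w|\le r_u+r_w$ give
\begin{equation}\label{eq:close}
|x_u-x_w|\le3\rho_t(x_w)\quad\text{whenever $uw\in E(H)$ and $u,w\notin V_t$.}
\end{equation}

\medskip\noindent\textbf{The invariants.} We construct Borel maps $\psi_t$ from $\R^d$ to the sites and $h_t:\R^d\to\cG$. Let $\psi_{-1}=\psi_0$ be constant with a clean site as value, and let $h_0\equiv1$. Round $t\ge1$ has three phases: we embed $W_t$, we construct $\psi_t$, and we construct $h_t$. The map $\psi_t$ arises from $\psi_{t-1}$ by choosing one step for each active tile $B\in\cT_t$ and translating all values on $B$ along it. For $v\in W_t$ we put $y^v=\psi_{t-1}(x_v)$ and $h^v=h_{t-1}(x_v)$. The vertex $v$ will be embedded in $\Pi(y^v)$.

For a vertex $w$ not yet embedded, let $L(w)$ be its set of embedded neighbors. If $L(w)\neq\varnothing$ has first element $u_1$, and the site $y$ lies in a common clean cell with $y^{u_1}$, put
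\[U(w,y)=U_{a(w)}\big(y,\;h^{u_1}g(y^{u_1},y)\big).\]
Its elements which are red-adjacent to all of $\phi(L(w))$ are the \emph{candidates} for $w$ at $y$. We say that $w$ is \emph{rich} at $y$ if there are at least $\beta^{|L(w)|}|U(w,y)|$ candidates. After round $t$ the following will hold. They are trivial for $t=0$.
\begin{enumerate}[label=(I\arabic*),itemsep=1pt]
\item For every $x$, the sites $\psi_{t-1}(z)$ and $\psi_t(z)$ with $z\in Q(x,3\rho_t(x))$ all lie in one clean cell.
\item If $z\in Q(x,3\rho_t(x))$, then $\|h_t(z)g(\psi_t(z),\psi_t(x))-h_t(x)\|\le10\kappa$.
\item If $w\notin V_t$ has a neighbor $u\in V_t$, then $y^u$ and $y=\psi_t(x_w)$ lie in a common clean cell, we have $\|h^ug(y^u,y)-h_t(x_w)\|\le31\kappa$, and $w$ is rich at $y$.
\end{enumerate}

\medskip\noindent\textbf{Controlling congestion.} We first give a rule for the choice of steps which keeps every pool almost empty. A \emph{token} is a pair $(B,y)$ with $B\in\cT_t$ and $y=\psi_t(x_v)$ for some $v\notin V_t$ with $x_v\in B$. For $t\ge1$ we fix one such $v$ and declare the \emph{parent} to be the token $(B',\psi_{t-1}(x_v))$, where $x_v\in B'\in\cT_{t-1}$. Thus a token is reached from its parent by one step. By (I1) and (S2), the sites of the tokens of one tile lie in a common cell. Hence there are at most $2^m$ of them, and they lie in different orbits because their parities differ. The same holds for their parents. By (S5), there are at most $2^mM\Delta n$ tokens and each has at most $M\Delta^2$ children.

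Let $\theta=\delta/(8M\Delta^2)$. At any time, let $S\subseteq\cC_\varnothing$ be the $\theta$-closure of the set of orbits occupied by tokens. Since $|\cC_\varnothing|\ge pn$, Lemma~\ref{lem:closure} applies by our choice of $p$. We keep $S$ linearly ordered. When it grows, we append the new elements, ordering them from last to first by the second assertion of that lemma. The previous set was $\theta$-closed, so every $\omega\in S$ satisfies
\begin{equation}\label{eq:back}
A(\omega,\{\omega'\in S:\omega'\le\omega\})<2\theta .
\end{equation}
An $i$-step at $\omega\in S$ is \emph{forbidden} if it leads to some $\omega'\le\omega$, or if more than $KpM\Delta^2/(\delta p_i)$ tokens have already been reached along it. Here steps are counted in the quotient. We never create a token along a forbidden step.

Consequently every token other than the initial one reaches its orbit from an earlier orbit. By~\eqref{eq:back}, the number of tokens in any orbit is at most
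\[1+2\theta\Big(Kp+\frac{KpM\Delta^2}{\delta}\Big)\le Kp .\]
So at most $KpM\Delta^2$ tokens are reached from any orbit, and at most a $(2\theta+\delta)$-fraction of its $i$-steps are forbidden.

For $v\in W_t$, the site $y^v$ belongs to a token whose tile is in $\cT_{t-1}$ and contains $x_v$. By (S5), a token serves at most $M\Delta^2$ vertices in this way. A vertex of $X$ lies in at most $(Kp)^D$ sites. By the choice of $s$, it follows that
\begin{equation}\label{eq:used}
\text{at most a $1/D$-fraction of any pool ever maps to vertices used by $\phi$.}
\end{equation}

\medskip\noindent\textbf{Phase 1: embedding $W_t$.} We embed the vertices of $W_t$ in order. Consider a vertex $w$ not yet embedded with $L(w)\ne\varnothing$, and put $y=\psi_{t-1}(x_w)$. If $w\notin V_t$, then $L(w)\subseteq W_t$ by (S1). In that case $y$ and the sites $y^u$, $u\in L(w)$, span a clean cell $c(w)$, by~\eqref{eq:close} and (I1). We maintain the following for all $w$ under consideration.
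\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item The vertex $w$ is rich at $y$.
\item Suppose that $w\notin V_t$ and that $i\in I$ is not a direction of $c(w)$. Then for at most an $|L(w)|\delta$-fraction of the $i$-steps, the extension of $c(w)$ is clean but $w$ is not rich at the translate of $y$.
\end{enumerate}
Initially (a) follows from (I3), and (b) is vacuous.

Let $u$ be the next vertex. Put $U=U(u,y^u)$ if $L(u)\ne\varnothing$. Otherwise put $U=U_{a(u)}(y^u,h^u)$ and regard all its elements as candidates. There are at least $\beta^M|U|$ candidates. Let $w$ be a later neighbor of $u$, with $y$ as above, and interpret $U(w,\cdot)$ and $c(w)$ with $u$ added to $L(w)$. Write $U=U_{a(u)}(y^u,h)$ and $U(w,y)=U_{a(w)}(y,h')$. By (I2) or (I3), according as the first neighbor lies in $W_t$ or $W_{t-1}$,
\[\|h-h^u\|\le31\kappa\qquad\text{and}\qquad\|h'-h_{t-1}(x_w)\|\le31\kappa .\]
Now (I2) gives $\|hg(y^u,y)-h'\|\le72\kappa$, so $(U,U(w,y))$ is $(\eps,\beta)$-dense by (R4). The current candidates for $w$ form at least a $\beta^M\ge\eps$ fraction of $U(w,y)$; if $u$ is the first neighbor of $w$, they form all of it. Hence at most $\eps|U|$ choices of $\phi(u)$ violate (a) for $w$.

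For (b), fix $i$ and consider an $i$-step which gives a clean extension of $c(w)$. Let $y'$ be the translate of $y$. Two applications of (R2) turn $72\kappa$ into $74\kappa$, so $(U,U(w,y'))$ is $(\eps,\beta)$-dense as well. If $w$ is currently rich at $y'$, or $u$ is its first neighbor, then at most $\eps|U|$ choices of $\phi(u)$ leave $w$ not rich at $y'$. By Markov's inequality, at most $(\eps/\delta)|U|$ choices do so for more than a $\delta$-fraction of the $i$-steps. All other choices preserve (b) for $w$ and $i$, because the previous cell $c(w)$ is a face of the new one.

These conditions depend on $w$ only through $a(w)$, $L(w)$ and $y$. By (S4), \eqref{eq:close} and (I1), there are at most $\chi2^{M+m}$ such triples, however large the degree of $u$ is. So we exclude at most $\chi2^{M+m}(1+m/\delta)\eps|U|\le\beta^M|U|/2$ candidates. At least $\beta^M|\Pi(y^u)|/(2\sqrt D)$ remain. By~\eqref{eq:used} one of them maps to an unused vertex, which we take as $\phi(u)$.

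\medskip\noindent\textbf{Phase 2: choosing the steps.} Start with $\psi=\psi_{t-1}$ and treat the active tiles of $\cT_t$ one by one, maintaining (I1) with $\psi$ in place of $\psi_t$. Let $B$ be the next tile and fix $x\in B$. Choose $i\in I$ different from the directions already assigned to
\begin{itemize}[itemsep=0pt]
\item the tiles of $\cT_1,\dots,\cT_t$ which cut $Q_t(x)$, and
\item the tiles of $\cT_1,\dots,\cT_{t-1}$ which cut $Q_{t-1}(x_u)$, for some $u\in V_t$ having a neighbor $w\notin V_t$ with $x_w\in B$.
\end{itemize}
By (S2) and (S3), this excludes at most $M+M^2<m$ directions. Every earlier $i$-step was applied to all of $Q_t(x)$ or to none of it, and to none of it if it was taken in the present round. So the $i$th coordinates of $\psi_{t-1}$ and $\psi$ equal the same constant on $Q_t(x)$. Similarly, by~\eqref{eq:close}, $i$ is not a direction of $c(w)$ when $x_w\in B$. We choose an $i$-step with three properties.
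\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item It gives a clean extension of every clean cell spanned by a subset of $\psi_{t-1}(Q_t(x))\cup\psi(Q_t(x))$.
\item For every $w\notin V_t$ with $x_w\in B$ and $L(w)\ne\varnothing$, the extension of $c(w)$ is clean and $w$ is rich at the translate of $\psi_{t-1}(x_w)$.
\item It is not forbidden at the parent of any token of $B$.
\end{enumerate}
By (S2), the set in (i) has at most $2^{M+1}$ sites. By (S3) and (I1), at most $\chi2^{M+m}$ triples $(a(w),L(w),\psi_{t-1}(x_w))$ occur in (ii). In (iii) there are at most $2^m$ parents. By Lemma~\ref{lem:clean}, (b) and our bound on forbidden steps, only an $O_M(\delta)$-fraction of the $i$-steps fail. So a suitable step exists, and we translate $\psi$ along it on $B$.

Every box $Q(x',3\rho_t(x'))$ which meets $B$ lies in $Q_t(x)$, so (i) preserves (I1). When all active tiles have been treated, we set $\psi_t=\psi$.

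\medskip\noindent\textbf{Phase 3: averaging.} Abbreviate $g(\psi_{t-1}(z),\psi_{t-1}(x))$ to $g_{zx}$. Let $\bar h(x)$ be the average of the matrices $h_{t-1}(z)g_{zx}$ over $z\in Q(x,\rho_{t-1}(x))$. By (I2) it is within $10\kappa$ of $h_{t-1}(x)$. Define
\[h_t(x)=\pi(\bar h(x))\,g(\psi_{t-1}(x),\psi_t(x)).\]
Then $h_t(x)$ is within $20\kappa$ of $h_{t-1}(x)g(\psi_{t-1}(x),\psi_t(x))$. Together with~\eqref{eq:close}, (I2) for round $t-1$, and (R2) in the extension of $c(w)$, this gives the bound $31\kappa$ in (I3). The rest of (I3) is (ii).

To prove (I2), let $|x'-x|\le3\rho_t(x)$. By (S1), the boxes used to define $\bar h(x)$ and $\bar h(x')$ both lie in $Q(x,3\rho_{t-1}(x))$, and the uniform measures on them have total variation distance at most $1/100$. By (R2), the matrix $\bar h(x')g_{x'x}$ is within $\kappa$ of the average of $h_{t-1}(z)g_{zx}$ over the box of $x'$. This integrand stays within $10\kappa$ of the constant $h_{t-1}(x)$, so changing the box changes the average by less than $\kappa$. Hence $\|\bar h(x')g_{x'x}-\bar h(x)\|\le2\kappa$. The projection $\pi$ commutes with right multiplication by $\cG$, so (R3) gives
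\[\|\pi(\bar h(x'))g_{x'x}-\pi(\bar h(x))\|\le4\kappa .\]
By (I1), the old and new sites of $x$ and $x'$ lie in one clean cell. Two applications of (R2) now yield $\|h_t(x')g(\psi_t(x'),\psi_t(x))-h_t(x)\|\le6\kappa$. This proves (I2) and completes the round.

Since $V_t=V(H)$ for large $t$, the process ends with a red copy of $H$. The color was chosen before $H$, so Theorem~\ref{thm:ball} follows.\qed

\appendix
\section{Appendix}

Here we prove Lemma~\ref{lem:reg}. We use three standard facts about graphons~\cite{Lov}. A sequence of graphs whose homomorphism densities $t(F,\cdot)$ all converge has a limit graphon. Convergence of all these densities is equivalent to convergence in cut distance. Finally, a kernel bounded by $1$ with small cut norm has small operator norm on $L^2$.

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Let $N$ be the $k$-color Ramsey number of $K_\chi$, and put $\beta=1/\big(8k\binom N\chi\big)$. Suppose that the lemma fails for some $\eps>0$. Then it fails for a sequence of colored hosts with $D\to\infty$, and we may pass to subsequences.

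Give every pool the uniform probability measure. Let $\sigma$ denote a $D$-dimensional cube from a uniformly random orbit. Since $s\ge D$, with probability $1-o(1)$ a sample of $N$ points of $\Pi(\sigma)$ maps to $N$ distinct vertices, which form a clique. Hence some color, say red, satisfies
\begin{equation}\label{eq:cliques}
\E\,t(K_\chi,R_\sigma)\ge4\beta,
\end{equation}
where $R_c$ denotes the red adjacency kernel on $\Pi(c)$. We also view $R_c$ as an operator on $L^2(\Pi(c))$.

\medskip\noindent\textbf{Faces are representative.} Fix $\sigma$ and a real function $F$ of $\ell$ points of $\Pi(\sigma)$. Write $\E_cF$ for its mean over independent points of $\Pi(c)$. For a uniformly random $m$-set $I$ we have
\begin{equation}\label{eq:faces}
\E_I\max_{c}|\E_cF-\E_\sigma F|^2\le2^{m\ell}\,\frac mD\,\|F\|_\infty^2,
\end{equation}
where $c$ runs over the cells in $\sigma$. Indeed, let $\xi_i\in\{0,1\}^\ell$ list the $i$th coordinates of the $\ell$ points. These variables are independent. In the orthogonal (Efron--Stein) decomposition of $\E[F\mid\xi_1,\dots,\xi_D]$, each non-constant term survives conditioning on $(\xi_i)_{i\in I}$ with probability at most $m/D$. So the expected variance of $\E[F\mid\xi_i,\ i\in I]$ is at most $(m/D)\|F\|_\infty^2$. The event that all points lie in $\Pi(c)$ is determined by $(\xi_i)_{i\in I}$ and has probability at least $2^{-m\ell}$. Now~\eqref{eq:faces} follows from the Cauchy--Schwarz inequality.

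\medskip\noindent\textbf{Most pools look alike.} Fix a graph $F$ and put $\tau(c)=t(F,R_c)$. By~\eqref{eq:faces} with $m=1$, there is a direction $i$ for which the two facets $\sigma^0,\sigma^1$ obtained by fixing the $i$th coordinate satisfy $\E(\tau(\sigma^j)-\tau(\sigma))^2=o(1)$ for $j=0,1$. These facets are the ends of a uniformly random edge of a graph from Theorem~\ref{thm:JL}(ii). As $p\ge16$, the correlation of $\tau(\sigma^0)$ and $\tau(\sigma^1)$ is at most $1/2$. Hence $\operatorname{Var}\tau(\sigma)\le\frac12\operatorname{Var}\tau(\sigma)+o(1)$, so this variance tends to zero.

Pass to a subsequence on which $\E\,t(F,R_\sigma)$ converges for every $F$. Then $R_\sigma$ converges in probability, in cut distance, to a single graphon $W$. By~\eqref{eq:faces}, for random $I$ the same holds for all cells in $\sigma$. By~\eqref{eq:cliques}, $t(K_\chi,W)\ge4\beta$.

\medskip\noindent\textbf{A finite-dimensional model.} Write $W(\omega,\omega')=\sum_j\lambda_j\varphi_j(\omega)\varphi_j(\omega')$, with $|\lambda_1|\ge|\lambda_2|\ge\dots>0$ and bounded orthonormal functions $\varphi_j$. A positive measure of $\chi$-tuples have $W\ge3\beta$ on all their pairs. Take a refining sequence of finite partitions which generates the $\sigma$-algebra of the $\varphi_j$. We may take each part to be defined by confining finitely many $\varphi_j$ to intervals whose endpoints are attained with probability zero. By martingale convergence at a typical such tuple, there are parts $\Omega_1,\dots,\Omega_\chi$ of positive measure such that $W<3\beta$ on at most an $\eps^2/12$-fraction of $\Omega_a\times\Omega_{a'}$ whenever $a\ne a'$. Let $\nu$ be the least of their measures.

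Choose $\theta>0$ different from all $|\lambda_j|$, and let $q$ be the number of $j$ with $|\lambda_j|>\theta$. Put $\Phi=(\varphi_1,\dots,\varphi_q)^{\top}$ and $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_q)$, and let $\mu$ be the distribution of $\Phi$ on the Euclidean space $\R^q$. We take $\theta$ so small that $\Omega_a=\Phi^{-1}(Y_a)$ for boxes $Y_a\subseteq\R^q$ with $\mu$-null boundary, that $2^{m+1}\theta\le\beta\eps^2\nu^2/4$, and that
\begin{equation}\label{eq:model}
\int_{Y_a\times Y_{a'}}(3\beta-v^\top\Lambda v')_+\,d\mu(v)\,d\mu(v')\le\tfrac12\beta\eps^2\mu(Y_a)\mu(Y_{a'})\qquad(a\ne a').
\end{equation}
The last condition can be met because the expansion of $W$ converges in $L^2$. Let $\cG$ be the compact group of orthogonal $q\times q$ matrices which preserve $\mu$ and commute with $\Lambda$. From now on, implicit constants may depend on $m$ and on this model, but not on $D$.

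\medskip\noindent\textbf{Frames.} Let $\eta>0$ be small. A \emph{frame} on a cell $c$ is a map $f:\Pi(c)\to\R^q$, bounded in norm by $\sqrt q/\theta$, such that $\|R_cf-\Lambda f\|_2\le\eta$ and the distribution of $f$ is within $\eta$ of $\mu$ in the Wasserstein distance $W_1$. Call $c$ \emph{regular} if it has a frame which restricts to a frame on every face, and for every face $c'$ the operator $R_{c'}$ has at most $q$ eigenvalues of modulus greater than $\theta$. This notion is $\Gamma$-invariant and passes to faces.

For fixed $\eta$ and random $I$, the cube $\sigma$ is regular with probability $1-o(1)$. The condition on eigenvalues follows from the convergence to $W$. To find a frame, realize $R_\sigma$ on the space of $W$ so that $\|R_\sigma-W\|_{\rm op}=o(1)$. Then $f=\Lambda^{-1}R_\sigma\Phi$ is a function on $\Pi(\sigma)$ bounded by $\sqrt q/\theta$, and $\|f-\Phi\|_2=o(1)$. So it satisfies the frame conditions with error $o(1)$. The quantity $\|R_cf-\Lambda f\|_2^2$ is the mean of a bounded function of three points of $\Pi(c)$. The distribution of $f$ is determined to any fixed accuracy by the means of boundedly many bounded functions of one point. Thus~\eqref{eq:faces} shows that $f$ restricts to a frame on all faces with probability $1-o(1)$. The faces of $\sigma$ of each type are uniformly distributed, so for large $D$ some choice of $I$ satisfies (R1). Fix such an $I$.

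It remains to check the other assertions when $\eta$ is small enough in terms of the model. Let $f$ be a frame on a regular cell $c$, and let $E$ be the span of the eigenvectors of $R_c$ with eigenvalues of modulus greater than $\theta$. Each coordinate of $f$ is within $\eta/(|\lambda_q|-\theta)$ of $E$, and their Gram matrix is within $O(\eta)$ of the identity. As $\dim E\le q$, they are within $O(\eta)$ of an orthonormal basis of $E$. In particular
\begin{equation}\label{eq:op}
\text{the kernel }R_c(u,u')-f(u)^\top\Lambda f(u')\text{ has operator norm at most }2\theta .
\end{equation}
If $f'$ is another frame on $c$, then $\|f'-Lf\|_2=O(\eta)$ for a matrix $L$ of norm $O(1)$. The frame conditions show that $\|L\Lambda-\Lambda L\|=O(\eta)$ and that $L$ moves $\mu$ by $O(\eta)$. A matrix preserving $\mu$ is orthogonal, since the second moment matrix of $\mu$ is the identity. By compactness, therefore,
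\begin{equation}\label{eq:unique}
\|f'-gf\|_2\le\gamma\quad\text{for some }g\in\cG,
\end{equation}
where $\gamma=\gamma(\eta)>0$ tends to zero with $\eta$.

\medskip\noindent\textbf{Matching the frames.} For each regular cell $c$ fix a frame $f_c$ as in the definition of regularity. For each site $y$ of $c$, use~\eqref{eq:unique} to choose $g_{c,y}\in\cG$ with $\|f_c|_{\Pi(y)}-g_{c,y}f_y\|_2\le\gamma$. If $y$ and $y'$ span the regular cell $c$, put $g(y,y')=g_{c,y}^{-1}g_{c,y'}$.

Let $\hat c$ be any regular cell containing $c$. By~\eqref{eq:unique}, the restriction of $f_{\hat c}$ to $\Pi(c)$ is within $\gamma$ of $gf_c$ for some $g\in\cG$. Restricting further to a site increases $L^2$ distances by a factor of at most $2^{m/2}$. Since the coordinates of a frame are almost orthonormal, we get $g_{\hat c,y}=gg_{c,y}+O(\gamma)$, and likewise for $y'$. Hence $g(y,y')=g_{\hat c,y}^{-1}g_{\hat c,y'}+O(\gamma)$. This proves (R2) with $\kappa=\sqrt\gamma$. The group $\cG$ is a compact smooth submanifold of the space of matrices, so (R3) holds once $\kappa$ is small~\cite[Section 4]{Fed}.

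Finally, define
\[U_a(y,h)=\{u\in\Pi(y):hf_y(u)\in Y_a\}.\]
For the rest of the proof, $o(1)$ refers to $\eta\to0$. The distribution of $hf_y$ is within $\eta$ of $\mu$, so this set has measure $\mu(Y_a)+o(1)$, which exceeds $1/\sqrt D$ for large $D$.

Suppose that $\|hg(y,y')-h'\|\le100\kappa$, and let $c$ be the cell spanned by $y$ and $y'$. Then $hf_y$ and $h'f_{y'}$ are within $O(\kappa)$ of the restrictions of the single function $hg_{c,y}^{-1}f_c$. Let $Z\subseteq U_a(y,h)$ and $Z'\subseteq U_{a'}(y',h')$ have relative size at least $\eps$, and let $\zeta$ be the measure of $Z\times Z'$ in $\Pi(y)\times\Pi(y')$. Then $\zeta\ge\eps^2\mu(Y_a)\mu(Y_{a'})-o(1)$. The group $\cG$ preserves the form $v^\top\Lambda v'$. So by~\eqref{eq:op} and then~\eqref{eq:model}, the red pairs in $Z\times Z'$ have measure at least
\[\int_{Z\times Z'}(hf_y)^\top\Lambda\,(h'f_{y'})-2^{m+1}\theta-o(1)\ \ge\ 3\beta\zeta-\tfrac34\beta\eps^2\mu(Y_a)\mu(Y_{a'})-o(1)\ \ge\ \beta\zeta .\]
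This is (R4). Thus the conclusion of the lemma holds for all large $D$ in our subsequence, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Beck1} J. Beck. On size Ramsey number of paths, trees, and circuits I. \emph{J. Graph Theory} 7 (1983).
\bibitem{Beck2} J. Beck. On size Ramsey number of paths, trees and circuits II. In \emph{Mathematics of Ramsey Theory}, Springer, 1990.
\bibitem{Berger} S. Berger, Y. Kohayakawa, G. S. Maesaka, T. Martins, W. Mendon\c ca, G. O. Mota and O. Parczyk. The size-Ramsey number of powers of bounded degree trees. arXiv:1907.03466.
\bibitem{CS} G. Chen and R. H. Schelp. Graphs with linearly bounded Ramsey numbers. \emph{J. Combin. Theory Ser. B} 57 (1993).
\bibitem{CNT} D. Conlon, R. Nenadov and M. Truji\'c. On the size-Ramsey number of grids. arXiv:2202.01654.
\bibitem{DO} G. Ding and B. Oporowski. Some results on tree decomposition of graphs. \emph{J. Graph Theory} 20 (1995).
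\bibitem{DKMPS} N. Dragani\'c, M. Kaufmann, D. Munh\'a Correia, K. Petrova and R. Steiner. Size-Ramsey numbers of structurally sparse graphs. arXiv:2307.12028.
\bibitem{EFRS} P. Erd\H os, R. J. Faudree, C. C. Rousseau and R. H. Schelp. The size Ramsey number. \emph{Period. Math. Hungar.} 9 (1978).
\bibitem{EK} S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{Proc. STOC}, 2016.
\bibitem{Fed} H. Federer. Curvature measures. \emph{Trans. Amer. Math. Soc.} 93 (1959).
\bibitem{FP} J. Friedman and N. Pippenger. Expanding graphs contain all small trees. \emph{Combinatorica} 7 (1987).
\bibitem{GH} A. Gir\~ao and E. Hurley. Embedding induced trees in sparse expanding graphs. Preprint, 2024.
\bibitem{HK} P. E. Haxell and Y. Kohayakawa. The size-Ramsey number of trees. \emph{Israel J. Math.} 89 (1995).
\bibitem{JL} B. W. Jordan and R. Livn\'e. The Ramanujan property for regular cubical complexes. \emph{Duke Math. J.} 105 (2000). arXiv:math/9907214.
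\bibitem{KLWY} N. Kam\v cev, A. Liebenau, D. R. Wood and L. Yepremyan. The size Ramsey number of graphs with bounded treewidth. arXiv:1906.09185.
\bibitem{KB} G. Kant and H. L. Bodlaender. Triangulating planar graphs while minimizing the maximum degree. \emph{Inform. and Comput.} 135 (1997).
\bibitem{KMW} W. B. Kinnersley, K. G. Milans and D. B. West. Degree Ramsey numbers of graphs. \emph{Combin. Probab. Comput.} 21 (2012).
\bibitem{LPY} S. Letzter, A. Pokrovskiy and L. Yepremyan. Size-Ramsey numbers of tight paths. arXiv:2507.01498.
\bibitem{Lov} L. Lov\'asz. \emph{Large Networks and Graph Limits}. American Mathematical Society, 2012.
\bibitem{LS} L. Lov\'asz and B. Szegedy. The automorphism group of a graphon. \emph{J. Algebra} 421 (2015).
\bibitem{RS} V. R\"odl and E. Szemer\'edi. On size Ramsey numbers of graphs with bounded degree. \emph{Combinatorica} 20 (2000).
\bibitem{Ste} K. Stephenson. \emph{Introduction to Circle Packing}. Cambridge University Press, 2005.
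\bibitem{Tik} K. Tikhomirov. On bounded degree graphs with large size-Ramsey numbers. \emph{Combinatorica} 44 (2024).
\bibitem{Vas} J. Vasilis. The ring lemma in three dimensions. \emph{Geom. Dedicata} 152 (2011).
\end{thebibliography}
\end{document}
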